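# The planar balanced excited random walk is recurrent and has range of order $n/\log^2 n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The balanced excited random walk on $\mathbb Z^2$ takes a symmetric horizontal step on its first departure from a site, and a symmetric vertical step on every later departure. We prove that it almost surely visits every site infinitely often, as conjectured by Benjamini, Kozma and Schapira. We also prove that its range at time $n$ has order $n/\log^2 n$. The previous bounds were $n^{4/7-o(1)}$ and $n/\sqrt{\log\log n}$. One ingredient is a universal estimate: a planar martingale with bounded steps visits at most $Cn/\log n$ unit squares on average in $n$ steps.

## 1. Introduction

Consider a walk that chooses among $\ell$ centred step laws according to its past. Eldan, Nazarov and Peres [ENP], building on Peres, Popov and Sousi [PPS], proved that if $d\ge3$, $d>\ell$ and the laws are nondegenerate, then every such walk in $\mathbb R^d$ is transient. In the plane there is no corresponding recurrence theorem, because centred walks can be transient [MPW]. The question there is whether natural self-interactions preserve recurrence.

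The basic examples are the balanced excited walks $M(d,d_1,d_2)$ on $\mathbb Z^d$, where $d_1+d_2\ge d$ [BKS, CPR]. The first departure from a site is a simple random walk step in the first $d_1$ coordinates. Later departures are simple random walk steps in the last $d_2$ coordinates.

### Previous results

* All these walks are transient when $d\ge3$. This is due to Benjamini, Kozma and Schapira [BKS], Peres, Schapira and Sousi [PSS], Camarena, Panizo and Ramírez [CPR], Peres and Qin [PQ], and Qin [Q2].
* Qin [Q1] proved that $M(2,1,2)$ is recurrent, with range asymptotic to $\pi n/\log n$. He also proved recurrence for possibly inhomogeneous balanced cookie perturbations of simple random walk whose total strength is below an explicit threshold.
* Recurrence of $M(2,1,1)$ was conjectured in [BKS] and is listed as open in [AHR, Q1, Q2]. Angel, Holmes and Ramírez [AHR] proved that almost surely either all sites or no sites are visited infinitely often. They bounded the range between $n^{4/7}/\log^2n$ and order $n/\sqrt{\log\log n}$. Their numerics suggested a range exponent near $0.78$, and they posed the problem of proving that it is less than $1$.

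### New results

Fix $p_1,p_2,\ldots\in[0,1]$. The walk $Z_t=(X_t,Y_t)$ starts at $0\in\mathbb Z^2$. On its $i$-th departure from any site, it takes each of the steps $\pm e_1$ with probability $p_i/2$, and each of $\pm e_2$ with probability $(1-p_i)/2$. We treat a degenerate case and an elliptic case:

* **(D)** $p:=p_1>0$, and $p_i=0$ for all $i\ge2$.
* **(E)** $0<\liminf_m\frac1m\sum_{i\le m}p_i\le\limsup_m\frac1m\sum_{i\le m}p_i<1$.

The main case is (D). It contains $M(2,1,1)$, with $p=1$, and $M(2,2,1)$, with $p=1/2$. Case (E) contains $M(2,1,2)$ and allows cookies of infinite total strength.

**Theorem 1.** In both cases, the walk almost surely visits every site of $\mathbb Z^2$ infinitely often.

This completes the classification: for $d\ge2$, the walk $M(d,d_1,d_2)$ is recurrent if and only if $d=2$.

Write $\mathcal R_n=\{Z_0,\dots,Z_{n-1}\}$ and $R_n=|\mathcal R_n|$. Put
$$\lambda_n=\begin{cases}\log n&\text{in case (D)},\\ 1&\text{in case (E)},\end{cases}\qquad\qquad \rho_n=\frac n{\lambda_n\log n}.$$

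**Theorem 2.** We have $\mathbb ER_n\le C\rho_n$ for $n\ge2$. For each $\eta>0$ there is $c_\eta>0$ such that $\mathbb P(R_n\ge c_\eta\rho_n)\ge1-\eta$ for all large $n$.

So the range of $M(2,1,1)$ has order $n/\log^2n$, both in mean and in probability. In particular, its range exponent is $1$.

**Theorem 3.** Let $(Z_t)_{t\le n}$ be any martingale in $\mathbb R^2$ with $Z_0=0$ and $\mathbb E|Z_n|^2\le V$. For $0<r\le\sqrt V/2$,
$$\mathbb E\,\mathrm{area}\Big(\bigcup_{t\le n}B(Z_t,r)\Big)\le \frac{C_0V}{\log(V/r^2)},$$
where $C_0$ is an absolute constant.

Hence no non-anticipating choice between horizontal and vertical steps beats the expected range of simple random walk by more than a constant factor. This answers a question of [BKS] for such strategies. It does not cover the rules in [AHR] that may look at future steps.

### Method and tools

Theorem 3, applied in stretched coordinates, gives the upper bound on the range. For the lower bound, the horizontal and vertical local times satisfy a second-order difference equation with martingale noise. We absorb the noise and apply an integrated maximum principle. This shows that the walk covers a set of size comparable to $\rho_n$ very densely. Finally, we pack walks of many different lengths into the plane. Their densely covered sets fill a positive fraction of it, which is incompatible with transience.

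Several ideas come from earlier work. Lemma 7 is an instance of Murat–Tartar compensated compactness [T]. Lemma 9 is in the spirit of Bourgain and Brezis [BB]. Stacks of instructions go back to Diaconis and Fulton [DF]. The conservation argument along a column in Section 7 is adapted from [AHR].

Besides basic martingale and ergodic theory, we use three published results.

* *Knight's theorem* [RY, Theorem V.1.9]. Pairwise orthogonal continuous local martingales $M_i$ starting at $0$ can be written, on an extended space, as $\beta_i(\langle M_i\rangle)$ with independent Brownian motions $\beta_i$.
* *Burkholder's inequality* [Bu]. A discrete martingale starting at $0$ satisfies $\mathbb EM_n^8\le C\,\mathbb E\big(\sum_t(\Delta M_t)^2\big)^4$.
* *The Burkholder–Wang weak-type inequality* [W]. If $M,M'$ are càdlàg martingales, $M'_0=0$, and $[M]-[M']$ is nonnegative and nondecreasing, then $\mathbb P(|M'_s|>y)\le2\,\mathbb E|M_s|/y$.

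Constants $c,C>0$ may change from line to line. They are absolute in Sections 2 and 4, and may depend on $(p_i)$ elsewhere. Further dependence is indicated.

## 2. Proof of Theorem 3

Realise the martingale on Wiener space, with $Z_t$ a function of the Brownian increments up to time $t$. The conditional expectations of $Z_n$ interpolate it by a continuous martingale. Scale so that $V=1$, and change time so that $\operatorname{tr}\langle Z\rangle_t=t$. The path ends at a stopping time $\tau$ with $\mathbb E\tau\le1$, after which we continue it by an independent Brownian motion.

The original path is covered by the pieces $Z[i,i+1]$ with $i=0$ or $i<\tau$. There are at most two of them on average, and whether $i<\tau$ is known at time $i$. It therefore suffices to treat $Z[0,1]$.

Let $\mathcal D_k$ be the family of half-open dyadic squares of side $2^{-k}$. Say that $Q$ is *hit* if $Z[0,1]$ meets its closure, and put
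$$\pi_k=\sum_{Q\in\mathcal D_k}|Q|\,\mathbb P(Q\text{ is hit}).$$
The sequence $\pi_k$ is nonincreasing, and $\pi_0\le C$ by Doob's inequality. We must show that $\pi_k\le C/k$.

Define the matrix-valued measure $\omega(E)=\int_0^1 1_E(Z_t)\,d\langle Z\rangle_t$. Its trace $\ell$ is the occupation measure, of total mass $1$. For a measure $\nu$, write $\nu_Q=\nu(Q)/|Q|$, and let $\nu_k$ be the function equal to $\nu_Q$ on each $Q\in\mathcal D_k$. For $x>0$ set
$$m_k(x)=\mathbb E\int_{\mathbb R^2}\min(\ell_k/x,1).$$
By concavity, $m_k(x)$ is nonincreasing in $k$. Also $m_k(x)\le\min(1/x,\pi_k)$.

**Lemma 4.** $\pi_k\le Cm_k(1)+C4^{-k}$.

*Proof.* Put $s=2^{-k}$. The squares hit during $[1-s^2,1]$ have expected total area at most $Cs^2$. Suppose $Q$ is first hit before time $1-s^2$. By Doob's inequality, with conditional probability at least $1/2$ the path stays within distance $s$ of the hitting point for a further time $s^2/2$. Then $\ell_{Q'}\ge1/18$ for $Q'=Q$ or for one of its eight neighbours. Sum over $Q$. ∎

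Let $\psi$ be a Lipschitz function on the unit square, with values in the symmetric matrices and with mean zero. Let $\psi_Q$ be its copy on $Q$, obtained by translating and dilating the argument. Put
$$\omega[\psi,Q]=|Q|^{-1}\int_Q\operatorname{tr}(\psi_Q\,d\omega).$$
The next lemma bounds these fluctuations from above.

**Lemma 5.** For $J\ge0$ and $x>0$,
$$\mathbb E\sum_{k\ge J}\sum_{Q\in\mathcal D_k}|Q|\,\omega[\psi,Q]^2\,1\{\ell_Q\le2x\}\le C_\psi x^2\pi_J.$$

*Proof.* Each entry of $\omega$ is a fixed linear combination of three measures $\nu=e^{T}\omega e$ with $|e|=1$, and these satisfy $0\le\nu\le\ell$. It therefore suffices to treat $\nu[\psi,Q]=|Q|^{-1}\int_Q\psi_Q\,d\nu$ for scalar $\psi$. After dividing $\nu$ by $x$, we need the deterministic bound
$$\sum_{k\ge J}\sum_{Q\in\mathcal D_k}|Q|\,\nu[\psi,Q]^2\,1\{\nu_Q\le2\}\le C_\psi\int\Psi(\nu_J),\qquad \Psi(t)=1-e^{-t}.$$

For $Q\in\mathcal D_k$ and $i\ge1$, let $d_{Q,i}=\Psi(\nu_Q)-\operatorname{avg}_Q\Psi(\nu_{k+i})\ge0$. Suppose $\nu_Q\le2$, and put $y_i=\nu_{k+i}-\nu_Q$. This function has mean zero on $Q$, and $\operatorname{avg}_Q|y_i|\le4$. By Cauchy–Schwarz,
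$$d_{Q,i}=e^{-\nu_Q}\operatorname{avg}_Q(e^{-y_i}-1+y_i)\ge c\operatorname{avg}_Q\frac{y_i^2}{1+|y_i|}\ge c\,(\operatorname{avg}_Q|y_i|)^2 .$$

Let $\psi_i$ be obtained by averaging $\psi_Q$ over the squares of $\mathcal D_{k+i}$. Then $\psi_0=0$, $|\psi_i-\psi_{i-1}|\le C_\psi2^{-i}$, and $\psi_i\to\psi_Q$ uniformly. Hence
$$\nu[\psi,Q]^2=\Big(\sum_{i\ge1}\operatorname{avg}_Q(\psi_i-\psi_{i-1})y_i\Big)^2\le C_\psi\sum_{i\ge1}2^{-i}d_{Q,i}.$$
Telescoping gives $\sum_{k\ge J}\sum_{Q\in\mathcal D_k}|Q|\,d_{Q,i}\le i\int\Psi(\nu_J)$, and the bound follows. ∎

Martingale noise forces these fluctuations to be present. Comparing the two facts gives the following.

**Lemma 6.** Let $x\ge1$, and let $I$ be a set of $N$ integers, all at least $J$. For some $k\in I$,
$$m_k(x)\le m_k(2x)+C(x/N)^{1/7}\pi_J+C4^{-J}.$$

*Proof.* Put $\varepsilon=(x/N)^{1/7}$. We may assume $\varepsilon\le1/4$, since $m_k(x)\le\pi_J$. Fix four smooth radial bumps $\varphi_1,\dots,\varphi_4$ with disjoint supports inside the open unit square. Normalise them so that $\int\nabla\varphi_i\otimes\nabla\varphi_i=\mathrm{Id}$.

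For a dyadic square $Q$, let $M_i=\int_0^1\nabla(\varphi_i)_Q(Z_t)\cdot dZ_t$, and let $q_i$ be its quadratic variation. Then
$$q_i-\ell_Q=\omega[\nabla\varphi_i\otimes\nabla\varphi_i-\mathrm{Id},\,Q].$$
If $Z_0,Z_1\notin Q$, Itô's formula gives $M_i=\omega[-\tfrac12D^2\varphi_i,Q]$. Let $\Phi_Q$ be the largest absolute value of these eight expressions $\omega[\,\cdot\,,Q]$. All eight test functions have mean zero. We claim that
$$\mathbb P\big(\varepsilon x\le\ell_Q\le2x,\ \ \Phi_Q\le\varepsilon^3\sqrt x,\ \ Z_0,Z_1\notin Q\big)\le C\varepsilon\,\mathbb P(Q\text{ is hit}).\tag{1}$$

Condition on $Q$ being hit, and start the four stochastic integrals at the hitting time. They are orthogonal, so Knight's theorem gives $M_i=\beta_i(q_i)$ with independent Brownian motions $\beta_i$. On the event in (1), there is a point
$$t\in\varepsilon^3x\mathbb Z\cap[\varepsilon x/2,\,2x]$$
such that every $q_i$ lies in $[t,t+3\varepsilon^3x]$. For this $t$ and all four $i$,
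$$|\beta_i(t)|\le\varepsilon^3\sqrt x+\max_{0\le s\le3\varepsilon^3x}|\beta_i(t+s)-\beta_i(t)|.$$
For fixed $t$ and $i$ the two sides are independent, so this inequality has probability at most $C\sqrt{\varepsilon^3x/t}\le C\varepsilon$. There are at most $2\varepsilon^{-3}$ choices of $t$. The total probability is thus at most $C\varepsilon^{-3}\varepsilon^4$, which proves (1).

It follows from (1) that
$$\mathbb E\Big[\frac{\ell_Q}x;\ \ell_Q\le2x\Big]\le C\varepsilon\,\mathbb P(Q\text{ is hit})+2\,\mathbb P(Z_0\in Q\text{ or }Z_1\in Q)+\frac{2\,\mathbb E[\Phi_Q^2;\ \ell_Q\le2x]}{\varepsilon^6x}.$$
Multiply by $|Q|$ and sum over $\mathcal D_k$. The resulting left side is at least $m_k(x)-m_k(2x)$. Average over $k\in I$ and apply Lemma 5. The right side is then at most
$$C\big(\varepsilon+\varepsilon^{-6}x/N\big)\pi_J+C4^{-J}=2C\varepsilon\pi_J+C4^{-J}.\qquad∎$$

To finish the proof of Theorem 3, fix a small $\theta\in(0,1)$ and let $J$ be large. Choose $q$ with $2^q\le\theta J<2^{q+1}$, and put $x_i=2^{q-i}$. In $[J,2J]$ choose successive disjoint intervals $I_1,\dots,I_q$, where $I_i$ contains $\lceil2^{-i/2}J/5\rceil$ integers.

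Apply Lemma 6 to each pair $(x_i,I_i)$, and chain the inequalities using monotonicity in $k$. Since $x_i/|I_i|\le5\theta2^{-i/2}$, we obtain
$$m_{2J}(1)\le m_J(x_0)+C\theta^{1/7}\pi_J+CJ4^{-J}.$$
Now $m_J(x_0)\le2/(\theta J)$. For a small enough fixed $\theta$, Lemma 4 gives $\pi_{2J}\le C/J+\pi_J/4$ for all large $J$. Hence $J\pi_J$ is bounded along powers of two, and monotonicity gives $\pi_k\le C/k$. ∎

## 3. The upper bound on the range

We return to the lattice walk. In case (E), Theorem 3 with $V=n$ and $r=1$ gives $\mathbb ER_n\le Cn/\log n$.

In case (D), horizontal steps occur only on first departures, so $\mathbb EX_n^2\le\mathbb ER_n$. Let $1\le\lambda\le n^{1/4}$. Apply Theorem 3 to $(\lambda X_t,Y_t)$ with $r=\lambda$ and $V=\lambda^2\mathbb ER_n+n$. The union of discs contains $R_n$ disjoint $\lambda\times1$ cells, so
$$\lambda\,\mathbb ER_n\le\frac{2C_0(\lambda^2\mathbb ER_n+n)}{\log n}.$$
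For large $n$, take $\lambda=(\log n)/(4C_0)$. This gives $\mathbb ER_n\le16C_0^2\,n/\log^2n$. In both cases, therefore,
$$\mathbb ER_n\le C\rho_n,\qquad \mathbb EX_n^2\le Cn/\lambda_n^2,\qquad \mathbb EY_n^2\le n.\tag{2}$$

## 4. Three lemmas on a torus

Let $\mathbb T=(\mathbb Z/L\mathbb Z)^2$. Functions on $\mathbb T$ are real, and norms and inner products use counting measure. Define
$$Af(z)=2f(z)-f(z+e_1)-f(z-e_1),\qquad Bf(z)=2f(z)-f(z+e_2)-f(z-e_2).$$
These operators have Fourier symbols $\sigma_1$ and $\sigma_2$, where $\sigma_i(k)=|1-e^{\mathrm ik_i}|^2$. Functions of $A$ and $B$ are defined through their symbols, with $0/0=0$. Parseval's identity reads $\|f\|_2^2=\operatorname{avg}_k|\hat f(k)|^2$.

**Lemma 7.** If $Af+Bg=\sqrt{AB}\,w$ and $\sum g=0$, then $\langle f,g\rangle\le\frac14\|w\|_2^2$.

*Proof.* At every frequency,
$$4\sigma_1\sigma_2\operatorname{Re}\big(\hat f\,\overline{\hat g}\big)\le|\sigma_1\hat f+\sigma_2\hat g|^2=\sigma_1\sigma_2|\hat w|^2.$$
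This handles the frequencies with $\sigma_1\sigma_2>0$. If exactly one $\sigma_i$ vanishes, the equation forces $\hat f\,\overline{\hat g}=0$. Finally $\hat g(0)=0$. ∎

The next lemma is the integrated maximum principle. We write $f_\pm=\max(\pm f,0)$.

**Lemma 8.** If $Af+Bg=\sqrt{AB}\,w$ and $\sum g\le0$, then
$$\sum\big(f_+g_+-f_+g_--f_-g_+\big)\le\tfrac14\|w\|_2^2 .$$

*Proof.* By subtracting small positive constants and passing to the limit, we may assume that $f$ and $g$ never vanish. Put $\alpha=\sqrt{|f/g|}$. Consider the Markov chain that jumps from $z$ to each horizontal neighbour at rate $\alpha(z)$, and to each vertical neighbour at rate $1/\alpha(z)$. Its stationary measure $\pi>0$ satisfies $A(\alpha\pi)+B(\pi/\alpha)=0$.

Choose $t\ge0$ so that $g'=g+t\pi/\alpha$ has sum zero, and put $f'=f+t\alpha\pi$. The pair $(f',g')$ satisfies the same equation, so $\langle f',g'\rangle\le\frac14\|w\|_2^2$ by Lemma 7. With $s=\sqrt{|fg|}$ we have
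$$f'g'=(t\pi+s\operatorname{sgn}f)(t\pi+s\operatorname{sgn}g).$$
This is at least $s^2$ if both signs are positive, at least $0$ if both are negative, and at least $-s^2$ otherwise. Summing over $\mathbb T$ proves the lemma. ∎

For $\mu>0$, let $\Pi_\mu=\mu^2B/(A+\mu^2B)$.

**Lemma 9.** For every $f$ and all $\mu,\eta>0$, one can write $\Pi_\mu f=a+\Pi_\mu^{1/2}f'$ with
$$\|a\|_\infty\le\eta,\qquad\|f'\|_2\le C\eta^{-3}\|f\|_8^4 .$$

*Proof.* We first show that for every $g$,
$$|\langle\Pi_\mu f,g\rangle|\le C\|f\|_8\,\|g\|_1^{3/4}\,\|\Pi_\mu^{1/2}g\|_2^{1/4}.\tag{3}$$
Let $\xi_t$ be the continuous-time walk with generator $-(A+\mu^2B)$, started uniformly on $\mathbb T$. Write $g_t=e^{-t(A+\mu^2B)}g$, and likewise $f_t$. Fix $s>0$ and consider the martingale $M_t=g_{s-t}(\xi_t)$, $t\le s$. Let $M'$ be the compensated sum of the jumps of $M$ that occur at vertical jumps of $\xi$.

The weak-type inequality gives $\mathbb P(|M'_s|>y)\le2\alpha/y$, where $\alpha=\|g\|_1/|\mathbb T|$. Computing brackets gives
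$$\mathbb E(M'_s)^2=\frac1{|\mathbb T|}\int_0^s2\mu^2\langle Bg_t,g_t\rangle\,dt\le\frac{\langle\Pi_\mu g,g\rangle}{|\mathbb T|}=:\beta^2$$
and
$$\mathbb E[M'_sf(\xi_s)]=\frac1{|\mathbb T|}\int_0^s2\mu^2\langle Bg_t,f_t\rangle\,dt\ \longrightarrow\ \frac{\langle\Pi_\mu f,g\rangle}{|\mathbb T|}\qquad(s\to\infty).$$
Integrating the tail bound $\min(2\alpha/y,\beta^2/y^2)$ yields $\|M'_s\|_{L^{8/7}}\le C\alpha^{3/4}\beta^{1/4}$. Hölder's inequality now gives (3), because the powers of $|\mathbb T|$ cancel.

By (3) and Young's inequality,
$$\langle\Pi_\mu f,g\rangle\le\eta\|g\|_1+C\eta^{-3}\|f\|_8^4\,\|\Pi_\mu^{1/2}g\|_2\qquad\text{for all }g.$$
The right side is the support function of the compact convex set of sums $a+\Pi_\mu^{1/2}f'$ obeying the stated bounds. By the separation theorem, $\Pi_\mu f$ belongs to that set. ∎

## 5. The thick set and the lower bound

Fix $\delta\in(0,1/2)$ and an integer $r\ge1$. Let $u(z)$ be the number of times $t<n$ with $Z_t=z$, and let $\chi=1_{\mathcal R_n}$. Let $P$ be the operator that averages over the lattice box $z+[-r,r]^2$. Define the *thick set*
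$$D_n=\{P\chi>1-\delta\}\quad\text{in case (D)},\qquad\qquad D_n=\{u\ge r\}\quad\text{in case (E)}.$$
In both cases $|D_n|\le2R_n$, and paths with disjoint ranges have disjoint thick sets.

**Proposition 10.** For each $\eta>0$ there is $c=c(\eta,\delta)>0$, **independent of $r$**, such that
$$\mathbb P(|D_n|\ge c\rho_n)\ge1-\eta\qquad\text{for all }n\ge n_0(\eta,\delta,r).$$

Together with (2), this proves Theorem 2. The rest of this section proves the proposition. Write $j=\log n$, and regard the path as lying in $\mathbb T$ with $L=n^4$. For large $n$ nothing wraps around the torus.

### 5.1. An equation for the local times

Let $\alpha_t$ be the conditional probability, given the past, that the step from $Z_t$ is horizontal. Put
$$h=\sum_{t<n}\alpha_t1_{Z_t},\qquad v=\sum_{t<n}(1-\alpha_t)1_{Z_t},$$
so that $h+v=u$. Define $F_0=2(1_0-1_{Z_n})$ and
$$F_1=Ah+2\!\!\sum_{\substack{t<n\\ \text{step horizontal}}}\!\!(1_{Z_{t+1}}-1_{Z_t}),\qquad F_2=Bv+2\!\!\sum_{\substack{t<n\\ \text{step vertical}}}\!\!(1_{Z_{t+1}}-1_{Z_t}).$$
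By telescoping,
$$Ah+Bv=F:=F_0+F_1+F_2 .$$
Each $F_i$ has sum zero, and $F_1,F_2$ are sums of martingale differences. Orthogonality gives $\mathbb E|\hat F_1|^2\le4\sigma_1\mathbb EX_n^2$ and $\mathbb E|\hat F_2|^2\le4\sigma_2n$. Also $|\hat F_0|^2\le8(\sigma_1X_n^2+\sigma_2Y_n^2)$. So (2) gives
$$\mathbb E|\hat F_i|^2\le C\,\frac n{\lambda_n^2}\,(\sigma_1+\lambda_n^2\sigma_2),\qquad i=0,1,2.\tag{4}$$

Let $\kappa=n^{-2}$ and $G_\mu=(\kappa+A+\mu^2B)^{-1}$, and denote its symbol by $\gamma_\mu$. For $1\le\mu\le2n^2$,
$$\operatorname{avg}\gamma_\mu\le Cj/\mu,\qquad\operatorname{avg}\,(\sigma_1+\sigma_2)\gamma_\mu\le C/\mu.\tag{5}$$
Indeed, comparison with an integral bounds the average of $\gamma_\mu$ over $k_2$ by
$$\frac1{L(\kappa+\sigma_1)}+\frac C{\mu\sqrt{\kappa+\sigma_1}}\le\frac{C}{\mu\sqrt{\kappa+\sigma_1}}.$$
Now average over $k_1$, and use $\sigma_2\gamma_\mu\le\mu^{-2}$.

In particular, $\|G_\mu f\|_\infty\le C(j/\mu)\|f\|_1$. Since $\kappa G_\mu$ is convolution with a probability measure, it follows that
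$$\|\kappa G_\mu f\|_\infty\le Cj/n,\qquad\|\kappa G_\mu f\|_2^2\le Cj\qquad\text{for }f=h,v.\tag{6}$$

For $\lambda\in[\lambda_n,n]$, define
$$a_0=\kappa G_\lambda h+G_\lambda F,\qquad b=\kappa G_\lambda v+\lambda^2G_\lambda F .$$
Then $Aa_0+Bb=(\kappa+A+\lambda^2B)G_\lambda F=F$. Hence
$$A(h-a_0)+B(v-b)=0,\qquad\sum(v-b)=0.\tag{7}$$
By (4) and (5), for $i=0,1,2$,
$$\mathbb E\|G_\lambda F_i\|_2^2\le\frac{Cnj}{\lambda_n^2\lambda},\qquad\mathbb E\big\langle(A+B)G_\lambda F_i,\,G_\lambda F_i\big\rangle\le\frac{Cn}{\lambda_n^2\lambda}.\tag{8}$$

### 5.2. Case (E)

Take $\lambda=1$. By (7) and Lemma 7, $\langle h-a_0,v-b\rangle\le0$. Therefore
$$\langle h,v\rangle\le\|u\|_2\big(\|a_0\|_2+\|b\|_2\big)+\|a_0\|_2\|b\|_2 .$$
Since $h(z)=p_1+\dots+p_{u(z)}$, condition (E) gives $hv\ge cu^2-Cu$ pointwise. With (6) and (8), this yields $\mathbb E\|u\|_2^2\le Cnj$.

By (2), with probability tending to $1$ we have $\sum_{D_n}u\ge n-rR_n\ge n/2$. On that event, Cauchy–Schwarz gives $|D_n|\ge n^2/(4\|u\|_2^2)$. Markov's inequality proves Proposition 10 in case (E).

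### 5.3. Case (D): absorbing the noise

Now $h=p\chi$, and $v\ge0$ is supported on $\mathcal R_n$ with $\sum v=n-pR_n$. We have no useful $\ell^2$ bound on $v$, so we need the correction to $h$ to be uniformly small.

**Lemma 11.** For each $\varepsilon>0$ and all large $n$, there are random functions $a,b,w$ on $\mathbb T$ such that
$$A(h-a)+B(v-b)=\sqrt{AB}\,w,\qquad\sum(v-b)=0,\qquad\|a\|_\infty\le\varepsilon,$$
and
$$\mathbb E\|w\|_2^2\le\varepsilon n,\qquad\mathbb E\|a\|_2^2\le\frac{Cn}{j^2},\qquad\mathbb E\|b\|_2^2\le C_\varepsilon j^2n,\qquad\mathbb E\langle(A+B)b,b\rangle\le C_\varepsilon jn .$$

*Proof.* Take $\lambda=Kj$, where $K=K(\varepsilon)\ge1$ is large. By (6) and (8), the function $b$ of Section 5.1 obeys the stated bounds, and $\mathbb E\|a_0\|_2^2\le Cn/j^2$. In view of (7), it remains to split $a_0=a+e$ so that $Ae=\sqrt{AB}\,w$, with suitable bounds.

*The vertical noise.* We put $G_\lambda F_2$ into $e$. Since $\hat F_2$ vanishes where $\sigma_2=0$, we have $AG_\lambda F_2=\sqrt{AB}\,w_*$, where $\hat w_*=\sqrt{\sigma_1}\,\gamma_\lambda\hat F_2/\sqrt{\sigma_2}$. By (5),
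$$\mathbb E\|w_*\|_2^2\le4n\operatorname{avg}\sigma_1\gamma_\lambda^2\le Cn/K .$$

*The horizontal noise.* Let $\mu_*$ be the number of the form $2^m\lambda$ in $[n^2,2n^2)$. Let $\mu$ run over $\lambda,2\lambda,4\lambda,\dots,\mu_*/2$. The resolvent identity gives
$$G_\lambda F_1=G_{\mu_*}F_1+\sum_\mu\Pi_\mu f_\mu,\qquad f_\mu=T_\mu F_1,\qquad T_\mu=3(A+\mu^2B)G_\mu G_{2\mu}.$$
The symbol of $T_\mu$ lies between $0$ and $3\gamma_\mu$. By (5), the function $H=\sum_\pm|T_\mu(1_{\pm e_1}-1_0)|$ therefore satisfies $\|H\|_2^2\le Cj/\mu$.

The martingale differences that make up $f_\mu(z)$ vanish except at first departures. The one corresponding to the first departure from $y$ is at most $3H(z-y)$ in absolute value. By Burkholder's inequality,
$$\mathbb Ef_\mu(z)^8\le C\,\mathbb E\Big(\sum_{y\in\mathcal R_n}H(z-y)^2\Big)^4\le C\|H\|_2^6\ \mathbb E\sum_{y\in\mathcal R_n}H(z-y)^2 .$$
Summing over $z$ and using (2), we get $\mathbb E\|f_\mu\|_8^8\le C(j/\mu)^4\,n/j^2$.

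Apply Lemma 9 with $\eta=(j/\mu)^{1/6}$, separately for each of the finitely many possible paths. It gives $\Pi_\mu f_\mu=a_\mu+\Pi_\mu^{1/2}f'_\mu$ with
$$\|a_\mu\|_\infty\le(j/\mu)^{1/6},\qquad\mathbb E\|f'_\mu\|_2^2\le C(j/\mu)^3\,n/j^2 .$$
Moreover $A\Pi_\mu^{1/2}f'_\mu=\sqrt{AB}\,w_\mu$, where $w_\mu=\mu\sqrt{A/(A+\mu^2B)}\,f'_\mu$. Thus $\mathbb E\|w_\mu\|_2^2\le C(j/\mu)\,n$.

*The splitting.* Set
$$e=G_\lambda F_2+\sum_\mu\Pi_\mu^{1/2}f'_\mu,\qquad w=w_*+\sum_\mu w_\mu,$$
$$a=a_0-e=\kappa G_\lambda h+G_\lambda F_0+G_{\mu_*}F_1+\sum_\mu a_\mu .$$
The ratios $j/\mu$ form a geometric sequence starting at $1/K$. Minkowski's inequality gives $\mathbb E\|w\|_2^2\le Cn/K$ and $\mathbb E\|e\|_2^2\le Cn/j^2$. The latter implies the $\ell^2$ bound on $a$. Since $\|F_0\|_1\le4$ and $\|F_1\|_1\le8n$,
$$\|a\|_\infty\le Cj/n+C/K+CK^{-1/6}.$$
Take $K$ large, and then $n$ large. ∎

### 5.4. Case (D): proof of Proposition 10

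Apply Lemma 11 with $\varepsilon\le p\delta/2$.

*Step 1: most of the time is spent where the range is dense.* The symbol of $1-P^2$ lies in $[0,1]$ and is at most $C_r(\sigma_1+\sigma_2)$. Apply $(1-P^2)^{1/2}$ to the equation in Lemma 11, and then use Lemma 7. This gives
$$\big\langle(1-P^2)(h-a),\,v-b\big\rangle\le\tfrac14\|w\|_2^2 .$$
Because $\chi=1$ on the support of $v$, we have $\langle(1-P^2)h,v\rangle=p\langle1-P\chi,Pv\rangle$. Hence
$$p\,\langle1-P\chi,Pv\rangle\le2\varepsilon n+\tfrac14\|w\|_2^2+\Xi,\qquad \Xi:=\|h-a\|_2\,\|(1-P^2)b\|_2 .\tag{9}$$
By (2) and Lemma 11,
$$\mathbb E\,\Xi\le C_{\varepsilon,r}\sqrt{(n/j^2)(jn)}=o(n).$$

*Step 2: that region is large.* For $S>0$, apply Lemma 8 to
$$f=P(h-a)-p(1-\delta/2),\qquad g=P(v-b)-S,$$
with $Pw$ in place of $w$. Our choice of $\varepsilon$ ensures that $|f|\le1$ and $\{f>0\}\subset D_n$.

Put $\beta=(|Pb|-S)_+$, so that $\beta\le(Pb)^2/S$. Then $g\ge Pv-2S-\beta$ and $g_+\le Pv+\beta$. Pointwise, therefore,
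$$f_+g_+-f_+g_--f_-g_+=f_+g-f_-g_+\ge f\,Pv-2Sf_+-|f|\beta .$$
Lemma 8 gives
$$\langle f,Pv\rangle\le2S|D_n|+\|b\|_2^2/S+\tfrac14\|w\|_2^2 .\tag{10}$$
On the other hand, by the definition of $f$,
$$\langle f,Pv\rangle\ge\tfrac12p\delta\,(n-pR_n)-\varepsilon n-p\,\langle1-P\chi,Pv\rangle .\tag{11}$$

Combining (9), (10) and (11), we obtain
$$\tfrac12p\delta n\le2S|D_n|+\Gamma,\qquad\Gamma:=3\varepsilon n+\|b\|_2^2/S+\tfrac12\|w\|_2^2+\Xi+R_n .$$
Choose $S=C_\varepsilon j^2/\varepsilon$, with $C_\varepsilon$ from Lemma 11. This does not depend on $r$. Then $\mathbb E\Gamma\le5\varepsilon n$ for large $n$. By Markov's inequality, with probability at least $1-20\varepsilon/(p\delta)$,
$$|D_n|\ge\frac{p\delta n}{8S}=\frac{p\delta\varepsilon}{8C_\varepsilon}\,\rho_n .$$
Taking $\varepsilon$ small proves Proposition 10, and with it Theorem 2. ∎

## 6. Packing walks of many lengths

Place at each site of $\mathbb Z^2$ an infinite stack of instructions. All instructions are independent, and the $i$-th one in each stack has the law of an $i$-th departure. For every $o\in\mathbb Z^2$, let $Z^o$ start at $o$ and follow the $i$-th instruction at $z$ on its own $i$-th departure from $z$. Thus all these walks read the same stacks from the top, and each has the law of our walk translated by $o$.

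Let $\mathcal U_r$ be the union of the thick sets $D_n$ of the walks $Z^o$, over all $o$ and all $n$. The law of $\mathcal U_r$ is translation invariant.

**Proposition 12.** There is $c(\delta)>0$ such that $\mathbb P(0\in\mathcal U_r)\ge c(\delta)$ for every $r$.

*Proof.* Let
$$Q_n=\big\{(x,y)\in\mathbb Z^2:\ |x|\le K\sqrt n/\lambda_n,\ \ |y|\le K\sqrt n\big\}.$$
By (2) and Doob's inequality, we can fix $K\ge1$ so that $\mathbb P(\mathcal R_n\subset Q_n)\ge3/4$. We have $|Q_n|\asymp n/\lambda_n$. Proposition 10 with $\eta=1/4$ therefore gives $c_1=c_1(\delta)>0$ such that
$$\mathbb E\big[\,|D_n|;\ \mathcal R_n\subset Q_n\big]\ge\frac{c_1|Q_n|}{\log n}\qquad\text{for all }n\ge n_0(\delta,r).\tag{12}$$

Let $\Lambda\ge6$ be an integer, to be fixed below independently of $r$. Let $m$ be large, and put $n_i=m^{\Lambda i}$ for $i=1,\dots,m$. For each $i$, tile $\mathbb Z^2$ by translates of $Q_{n_i}$, which we call tiles of *level* $i$. Attach to each such tile the first $n_i$ steps of the walk started at its centre.

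Call a tile *clean* if it meets the range of no walk of higher level. Call it *good* if it is clean and contains the range of its own walk. The walks of good tiles have pairwise disjoint ranges, and hence pairwise disjoint thick sets.

*At least half of the tiles of each level are clean on average.* Fix $k<i$ and one walk of level $i$. Use the coordinates $(\lambda_{n_i}x,y)$, in which each site occupies a cell of area $\lambda_{n_i}$. In these coordinates a tile of level $k$, together with its cells, has diameter at most $s=10K\sqrt{n_k}\log n_i$. For large $m$,
$$\log(n_i/s^2)\ge(i-k)\Lambda\log m-3\log m\ge\tfrac12(i-k)\Lambda\log m .$$
By (2), Theorem 3 applies with $V=Cn_i$ and radius $s$. It shows that the tiles of level $k$ met by this walk contain on average at most
$$\frac{Cn_i}{\lambda_{n_i}(i-k)\Lambda\log m}\le\frac{C|Q_{n_i}|}{(i-k)\Lambda\log m}$$
sites.

There is one walk of level $i$ per $|Q_{n_i}|$ sites. Consider a square whose side tends to infinity, with $m$ fixed. Boundary effects are negligible because the walks have bounded length. The expected fraction of its sites that lie in unclean tiles of level $k$ is asymptotically at most
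$$\sum_{i=k+1}^m\frac C{(i-k)\Lambda\log m}\le\frac{2C}\Lambda .$$
Fix $\Lambda$ so that this is at most $1/2$.

*Summing over the levels.* Whether a tile is clean depends only on the stacks outside it, because a walk reads no instruction in the tile before reaching it. For the tile's own walk, the random variable in (12) depends only on the stacks inside it. The two are therefore independent.

Take $m$ so large that (12) holds for every $n_i$. The thick sets of the good tiles of level $k$ then have expected density at least $c_1/(2\log n_k)$. All these sets are disjoint and lie in $\mathcal U_r$. Hence
$$\mathbb P(0\in\mathcal U_r)\ge\sum_{k=1}^m\frac{c_1}{2k\Lambda\log m}\ge\frac{c_1}{2\Lambda}.\qquad∎$$

## 7. Proof of Theorem 1

Let $U^o(z)\in[0,\infty]$ be the total number of visits of $Z^o$ to $z$, and put $W(z)=U^z(z)$. The following lemma is a standard consequence of the stack construction.

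**Lemma 13.** For all $o$ and $z$, we have $U^o(z)\le W(z)$. If $U^o(z)=\infty$, then $U^z\le U^o$ everywhere.

*Proof.* Let $\zeta$ be either the whole path $Z^o$, or that path stopped at its $m$-th visit to $z$. In either case, $\zeta$ enters each site $y\ne z$ at most as often as it departs from $y$.

Suppose that $Z^z$ is about to read, for the first time, an instruction not used by $\zeta$. Suppose also that this happens at a site $y\ne z$, from which $\zeta$ departs $k$ times. Then $Z^z$ has entered $y$ exactly $k+1$ times, through distinct instructions all used by $\zeta$. This is impossible. So the first instruction outside $\zeta$ can only be read at $z$.

If $\zeta$ is the stopped path, it uses finitely many instructions, and $m-1$ of them are at $z$. Hence $Z^z$ visits $z$ at least $m$ times. If $\zeta$ visits $z$ infinitely often, it uses every instruction at $z$, so $Z^z$ never reads an instruction outside $\zeta$. ∎

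### Case (E)

By Lemma 13, $\mathcal U_r\subset\{W\ge r\}$. Proposition 12 then gives $\mathbb P(W(0)=\infty)>0$.

Almost surely every stack contains each of the four steps infinitely often. So a walk that visits one site infinitely often visits all sites infinitely often. By Lemma 13, the event $\{W(0)=\infty\}$ is therefore translation invariant up to null sets. By ergodicity it has probability $1$, which proves the theorem in this case.

### Case (D)

Let $\iota(z)$ be the first instruction at $z$, and put
$$q(z)=1\{\iota(z-e_1)=e_1\}+1\{\iota(z+e_1)=-e_1\}-1\{\iota(z)=\pm e_1\}.$$
This is the net horizontal flow into $z$ for any walk that has departed from $z$ and from both its horizontal neighbours. Along a column, the variables $q(z)$ are i.i.d., centred and nondegenerate.

For $M\ge2$, let $I_z=\{z,z+e_2,\dots,z+(M-1)e_2\}$. Let $\partial I_z$ consist of four sites: the two ends of $I_z$, the site just below it and the site just above it. Every vertical step into or out of $I_z$ starts in $\partial I_z$.

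**Step 1: $\mathbb P(W(0)=\infty)>0$.** Suppose instead that $W$ is finite everywhere almost surely. Call $z$ *obstructed* if
$$\Big|\sum_{y\in I_z}q(y)\Big|>1+\sum_{y\in\partial I_z}W(y).$$
As $M\to\infty$, the left side tends to infinity in probability, while the right side is tight. Fix $M$ so that a site is obstructed with probability at least $1/2$.

If $z$ is obstructed, then no range $\mathcal R_n$ of any walk $Z^o$ contains the whole rectangle $I_z+\{-e_1,0,e_1\}$. Indeed, the net horizontal flow into $I_z$ would then be $\sum_{I_z}q$. But the total net flow into $I_z$ is at most $1$ in absolute value, and by Lemma 13 the net vertical flow is at most $\sum_{\partial I_z}W$ in absolute value.

Take $\delta=1/(12M)$. By the ergodic theorem, with probability tending to $1$ as $r\to\infty$, the box $[-r,r]^2$ contains the rectangles of at least $(2r+1)^2/4$ obstructed sites. Each site lies in at most $3M$ of these rectangles. On this event every range therefore misses at least a fraction $\delta$ of the box, so $0\notin\mathcal U_r$. Thus $\mathbb P(0\in\mathcal U_r)\to0$, contradicting Proposition 12.

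**Step 2: $W(0)=\infty$ almost surely.** Almost surely every stack contains both vertical steps infinitely often. So a walk that visits a site infinitely often does the same for every site in that column. By Lemma 13, the events $\{W(0)=\infty\}$ and $\{W(e_2)=\infty\}$ agree almost surely. The vertical shift of the stacks is ergodic, so by Step 1 they have probability $1$.

**Step 3: all columns are visited infinitely often.** For $p=1$ this also follows from the dichotomy in [AHR]. We give a direct proof for every $p$.

By Step 2, $U^0(e_2)=U^{e_2}(0)=\infty$ almost surely. Lemma 13 gives $U^0=U^{e_2}$. Hence $U:=U^0$ is equivariant under vertical shifts of the stacks. By ergodicity, there is a deterministic set $\mathcal N\subset\mathbb Z\setminus\{0\}$ such that, almost surely, $U$ is finite on the columns $x\in\mathcal N$ and infinite on all other columns. Moreover,
$$\theta_x=\mathbb P\big(U(x,y)\ge1\big)$$
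does not depend on $y$, and $\theta_x=1$ for $x\notin\mathcal N$.

Suppose that $x\in\mathcal N$, and put $I=I_{(x,0)}$. The walk enters $I$ finitely often, and leaves it equally often. So its net horizontal flow $\Delta_M$ into $I$ satisfies $|\Delta_M|\le\sum_{\partial I}U$. In particular, $\Delta_M$ is tight as $M\to\infty$. Since $|\Delta_M|\le2M$, bounded convergence gives $\mathbb E\Delta_M/M\to0$.

Whether a site is visited is independent of the stack at that site. Therefore
$$\frac{\mathbb E\Delta_M}M=\frac p2\,(\theta_{x-1}+\theta_{x+1}-2\theta_x).$$
So $\theta$ is bounded, harmonic on $\mathcal N$, and equal to $1$ on the nonempty set $\mathbb Z\setminus\mathcal N$. This forces $\theta\equiv1$, so every site is visited almost surely.

But then $\Delta_M=\sum_Iq$, which is not tight. This contradiction shows that $\mathcal N$ is empty. ∎

## References

[AHR] O. Angel, M. Holmes, A. Ramírez, *Balanced excited random walk in two dimensions*, Ann. Probab. 51 (2023), 1421–1448.

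[BKS] I. Benjamini, G. Kozma, B. Schapira, *A balanced excited random walk*, C. R. Math. Acad. Sci. Paris 349 (2011), 459–462.

[BB] J. Bourgain, H. Brezis, *On the equation div Y = f and application to control of phases*, J. Amer. Math. Soc. 16 (2003), 393–426.

[Bu] D. L. Burkholder, *Martingale transforms*, Ann. Math. Statist. 37 (1966), 1494–1504.

[CPR] D. Camarena, G. Panizo, A. Ramírez, *An overview of the balanced excited random walk*, arXiv:2002.05750.

[DF] P. Diaconis, W. Fulton, *A growth model, a game, an algebra, Lagrange inversion, and characteristic classes*, Rend. Sem. Mat. Univ. Politec. Torino 49 (1991), 95–119.

[ENP] R. Eldan, F. Nazarov, Y. Peres, *How many matrices can be spectrally balanced simultaneously?*, arXiv:1606.01680.

[MPW] M. Menshikov, S. Popov, A. Wade, *Non-homogeneous Random Walks*, Cambridge Tracts in Mathematics 209, Cambridge University Press.

[PPS] Y. Peres, S. Popov, P. Sousi, *On recurrence and transience of self-interacting random walks*, Bull. Braz. Math. Soc. 44 (2013), 841–867.

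[PQ] Y. Peres, S. Qin, *Transience of a balanced excited random walk with vertical motion on return visits*, arXiv:2611.41119.

[PSS] Y. Peres, B. Schapira, P. Sousi, *Martingale defocusing and transience of a self-interacting random walk*, arXiv:1403.1571.

[Q1] S. Qin, *Recurrence and range of the balanced excited random walk M(2,1,2)*, arXiv:2609.30045.

[Q2] S. Qin, *Transience of overlapping balanced excited random walks in dimensions at least three*, arXiv:2611.41075.

[RY] D. Revuz, M. Yor, *Continuous Martingales and Brownian Motion*, 3rd ed., Springer, 1999.

[T] L. Tartar, *Compensated compactness and applications to partial differential equations*, in Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV, Pitman, 1979, 136–212.

[W] G. Wang, *Differential subordination and strong differential subordination for continuous-time martingales and related sharp inequalities*, Ann. Probab. 23 (1995), 522–551.
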